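# The Grothendieck–Teichmüller group acts on all solvable number fields and all complex braid groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the restriction map $G_{\mathbb Q}\to\mathrm{Gal}(\mathbb Q^{\rm sol}/\mathbb Q)$ extends to the full profinite Grothendieck–Teichmüller group. We also extend the Galois action on the fundamental group of every Galois-stable hyperplane arrangement defined over $\mathbb Q^{\rm sol}$. This answers a question of Lochak and Marin on complex braid groups.

## 1. Introduction

The absolute Galois group $G_{\mathbb Q}$ embeds in Drinfeld's profinite group $\widehat{GT}$ [D, I1]. Whether they are equal is open. Equality would make every Galois action extend to $\widehat{GT}$, and two cases of this prediction have been singled out.

**Number fields.** Every homomorphism from $G_{\mathbb Q}$ to a finite abelian group extends to $\widehat{GT}$, through the character $\chi:\widehat{GT}\to\hat{\mathbb Z}^\times$. The non-abelian problem is raised in [LS2, §1.4] and [BCL]. The previous results are of three kinds.

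- Particular Kummer-type cocycles extend [I2, NS, M2]. An index-two subgroup of $\mathbb Z_2\rtimes\mathbb Z_2^\times$ is a common quotient of the two groups [BDHP].
- Certain Galois representations extend to subgroups of finite index [BCL].
- The commensurator of $G_{\mathbb Q}$ in $\widehat{GT}$ acts on $\overline{\mathbb Q}$, as do subgroups satisfying additional axioms [T, HMT].

**Complex braid groups.** Let $W$ be a finite complex reflection group and $U$ the complement of its reflecting hyperplanes. Lochak (for real $W$) and Marin [M1, Question 4] asked whether $\widehat{GT}$ acts on the profinite completion of $\pi_1(U/W)$, extending the Galois action. This was known for type $A$ [D], and for type $B$ and the groups $G(de,e,n)$ with $d>1$. See [M1], where further special cases are explored.

Let $\mathbb Q^{\rm sol}\subset\mathbb C$ be the maximal solvable extension of $\mathbb Q$. Write $\pi(X)$ for the profinite completion of the (orbifold) fundamental group of $X$.

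**Theorem A.** *The restriction map $G_{\mathbb Q}\to\mathrm{Gal}(\mathbb Q^{\rm sol}/\mathbb Q)$ extends to a continuous homomorphism*
$$\tau:\widehat{GT}\longrightarrow\mathrm{Gal}(\mathbb Q^{\rm sol}/\mathbb Q).$$

Thus every continuous homomorphism from $G_{\mathbb Q}$ to a prosolvable group extends to $\widehat{GT}$. By Shafarevich's theorem, every finite solvable group is a quotient of $\widehat{GT}$ onto which $G_{\mathbb Q}$ surjects.

**Theorem B.** *Let $U\subset\mathbb C^n$ be the complement of finitely many affine hyperplanes defined over $\mathbb Q^{\rm sol}$. Let $W\subset GL_n(\mathbb Q^{\rm sol})$ be a finite group preserving $U$. Suppose that $U$ and $W$ are stable under $G_{\mathbb Q}$, and let $p\in U(\mathbb Q)$.*

*Then the action of $G_{\mathbb Q}$ on $\pi(U/W,p)$ extends to a continuous action of $\widehat{GT}$. It preserves $\pi(U,p)$, and $\sigma$ sends a meridian of a hyperplane $h$ to the $\chi(\sigma)$-th power of a meridian of $\tau(\sigma)h$.*

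**Corollary C.** *The Lochak–Marin question has a positive answer for every finite complex reflection group.*

Indeed, every such group has a Galois-stable matrix model over an abelian number field ([MM]; see also [M1, §2.1]), and Theorem B applies to that model.

We do not prove $\widehat{GT}=G_{\mathbb Q}$, and our method does not reach non-solvable fields.

**Method.** Lochak, Nakamura and Schneps [LNS] carry Drinfeld's action across the hyperelliptic double cover by showing that it preserves the extra relations among Dehn twists. Our first step is a loosely similar descent, for the double covers $E\to\mathbb P^1$ of genus one, together with the isogenies of $E$ (§3). This step is also a version in families of Tsujimura's combinatorial Belyi cuspidalization [T].

Descent shows that $\widehat{GT}$ permutes the fundamental groups of curves of torsion points. These groups approximate the fundamental groups of elliptic arrangements (§4). Near the origin we find all rational hyperplane arrangements (§5). Radical extensions then appear as fixed loci of projective transformations of finite order (§6).

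## 2. Preliminaries

Put $G=\widehat{GT}$. Subgroups of profinite groups are closed, and $\langle g\rangle$ is the closed subgroup generated by $g$. A *meridian* of a divisor is any conjugate of a small positive loop around it. It generates a *meridian group*.

We often remove countably many divisors from a variety. A *level* is then the complement of finitely many of them, and $\pi$ means the inverse limit over all levels. The transition maps are onto, with kernels generated by meridians.

Let $B=\mathbb P^1\smallsetminus\{0,1,\infty\}$, with coordinate $\lambda$. In topological arguments we may shrink $B$ to a compact deformation retract. For a finite set $S$, let $M_S=M_{0,4+|S|}$ be the space of tuples $(\lambda,(x_s)_{s\in S})$, where $\lambda\in B$ and the $x_s$ are distinct points of $\mathbb P^1\smallsetminus\{0,1,\lambda,\infty\}$.

The group $\Gamma_S=\pi(M_S)$ has trivial centre. The kernel of forgetting one point is the free profinite fundamental group of the fibre. We use two published facts about $G$.

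**(F1)** [D, IM, HS] There is a continuous faithful outer action of $G$ on each $\Gamma_S$, extending the Galois action. It is compatible with permuting and forgetting marked points. An element $\sigma$ sends each meridian of a collision of two marked points to a conjugate of its $\chi(\sigma)$-th power.

**(F2)** [HMM] If $S\neq\emptyset$, then $\mathrm{Out}(\Gamma_S)=G\times\mathfrak S_{4+|S|}$.

Let $\tilde\Gamma_S\subset\mathrm{Aut}(\Gamma_S)$ be the preimage of $G$. It is a profinite extension of $G$ by $\Gamma_S$, and the forgetful maps extend to these groups. By (F1), $G$ acts on $\Gamma_S^{\rm ab}$ by $\chi$. Since monodromy fixes each puncture of a fibre, $\tilde\Gamma_S$ also preserves the conjugacy class, *within the fibre group*, of the meridian group of each puncture.

**Lemma 2.1.** *Let $X$ be a finitely punctured sphere. Let $\Delta\subset X$ be a punctured disc containing the base point, with punctures on both sides of $\partial\Delta$. Then $\pi(\Delta)$ injects into $\pi(X)$, and it is the fixed subgroup of any nonzero integer power of the Dehn twist about $\partial\Delta$.*

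*In particular, if $\xi$ is a meridian and $k$ is a nonzero integer, the centralizer and the normalizer of $\langle\xi^k\rangle$ both equal $\langle\xi\rangle$.*

*Proof.* The group $\pi(\Delta)$ is a free factor fixed by the twist. Let $w\notin\pi(\Delta)$. Choose a finite Galois cover $X'$ in which the lift $w'$ of $w$ joins different components of the preimage of $\Delta$. Let $\gamma_i$ be the components of the preimage of $\partial\Delta$.

A power of our automorphism lifts to the $e$-th power of the multitwist about the $\gamma_i$, with $e\ne0$. This changes the relative homology class of $w'$, with coefficients in $\hat{\mathbb Z}$, by
$$e\sum_i(w'\cdot\gamma_i)[\gamma_i].$$
The $[\gamma_i]$ are linearly independent, because each complementary component has a puncture. Some $w'\cdot\gamma_i$ is nonzero, because $w'$ has total intersection $\pm1$ with the boundary of its starting component. So $w$ is not fixed.

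For a disc with one puncture, the twist is conjugation by $\xi^{\pm1}$. The normalizer equals the centralizer because $\langle\xi\rangle$ injects into the abelianization. ∎

**Lemma 2.2.** *Let $P=P_n\to\dots\to P_0$ be surjections of profinite groups, and put $\Phi_i=\ker(P_i\to P_{i-1})$. Let $\tilde P$ be a profinite group in which $P$ and all the groups $\ker(P\to P_i)$ are normal. Suppose that $I_i\subset\Phi_i$ is its own normalizer in $\Phi_i$, and that $\tilde P$ preserves its $\Phi_i$-conjugacy class.*

*Then the subgroup $\mathcal D\subset\tilde P$ preserving every $I_i$ surjects onto $\tilde P/\ker(P\to P_0)$. The kernel is an iterated extension of the $I_i$.*

*Proof.* Correct a given element successively by lifts of elements of $\Phi_1,\dots,\Phi_n$. The correction in $\Phi_i$ is unique up to $I_i$. ∎

## 3. Descent along isogenies

Let $\mathcal E\to B$ be the family $y^2=x(x-1)(x-\lambda)$, and let $E$ be its fibre at the base point. Fix an odd integer $q\geq3$ and a nonempty finite set $S$.

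Define the Lattès map $\phi$ by $\phi(x(P))=x(qP)$. Its branch points are $0,1,\lambda,\infty$. Each branch point $b$ is fixed by $\phi$, and it is the only unramified point above $b$.

Let $Y\subset M_S$ be the open set on which $(\lambda,(\phi(x_s)))\in M_S$. There are two maps $Y\to M_S$: the inclusion $j$, and the connected finite étale cover $p$ given by $\phi$.

Let $\Omega=\prod_s\Omega_s$ be the fibre of $p$. For $\omega\in\Omega$, the stabilizer $\Gamma_\omega\subset\Gamma_S$ is $\pi(Y,\omega)$. So $j$ induces a surjection $j_\omega:\Gamma_\omega\to\Gamma_S$, defined up to conjugacy.

The action of $\Gamma_S$ on $\Omega$ extends to $\tilde\Gamma_S$ as follows. The quotient of $\ker(\Gamma_{\{s\}}\to\Gamma_\emptyset)$ by the squares of its meridians is $\hat{\mathbb Z}^2\rtimes\{\pm1\}$. The further quotient $E[q]\rtimes\{\pm1\}$ is the monodromy group of $\phi$, and $\tilde\Gamma_{\{s\}}$ acts on it by conjugation. Taking stabilizers identifies $\Omega_s$ with the set of involutions in this group, equivariantly for $\Gamma_{\{s\}}$. This defines the action on each $\Omega_s$.

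**Lemma 3.1 (descent).** *If $\nu\in\tilde\Gamma_S$ lies over $\sigma\in G$, then $g\mapsto j_{\nu\omega}(\nu g\nu^{-1})$ is conjugate to $\sigma\circ j_\omega$.*

*Proof.* This is clear for $\nu\in\Gamma_S$, so we may assume $\nu\omega=\omega$.

Let $I\subset\Gamma_S$ be a meridian group of a divisor $x_s=b$ or $x_s=x_t$. It is given by a profinite path towards that divisor. The lift of this path at $\omega$ leads to a divisor $\delta$ of $B\times(\mathbb P^1)^S$, with meridian group $I\cap\Gamma_\omega$. Call $I$ *old* if $\delta$ is the divisor we started from, and *new* otherwise. Then $\ker j_\omega$ is generated by the groups $I\cap\Gamma_\omega$ with $I$ new.

For $x_s=b$, the ramification of $\phi$ shows that $I$ is old exactly when $I\subset\Gamma_\omega$.

For $x_s=x_t$, let $C$ be the normalizer of $I$ in $\Gamma_S$. The group of a punctured neighbourhood of the divisor contains $I$, centralizes it, and surjects onto $\Gamma_{S\smallsetminus\{t\}}$. By Lemma 2.1 it equals $C$. Hence the path identifies $\Omega_s$ and $\Omega_t$ as $C$-sets. Since $C$ surjects onto $\Gamma_{\{s\}}$, distinct points of $\Omega_s$ have distinct stabilizers in $C$. So $I$ is old exactly when $\omega_s$ and $\omega_t$ have the same stabilizer in $C$.

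Both criteria are invariant under $\nu$. Therefore $\nu$ descends through $j_\omega$ to an automorphism $\nu'$ of $\Gamma_S$.

Write the outer class of $\nu'$ as $(\sigma',\beta)$ using (F2). The automorphism $\nu'$ preserves the class of meridian groups of each divisor $x_s=b$. Different pairs of marked points have non-conjugate meridian groups, as forgetting a point shows. So $\beta$ preserves every pair $\{s,b\}$, and $\beta=1$.

Finally, $p$ and $j$ are maps over $B$, so $\nu'$ induces $\sigma$ on $\Gamma_\emptyset$. Hence $\sigma'=\sigma$. ∎

Let $t=(t_s)\in E[q]^S$, with the $x(t_s)$ finite and distinct. Analytic continuation of $(\lambda,(x(t_s)))$ gives a curve $B_t\subset M_S$, finite étale over $B$. Let $H(t)\subset\Gamma_S$ be the image of $\pi(B_t)$, defined up to conjugacy.

**Lemma 3.2.** *For each $\sigma\in G$ there is $\alpha\in\mathrm{Aut}(E[q])$ such that $\sigma(H(t))$ is conjugate to $H(\alpha t)$.*

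*Proof.* Write $S=\{1,\dots,r\}$. Let $R\subset M_S$ be the region $1\ll|x_1|\ll\dots\ll|x_r|$, which is homotopy equivalent to $B\times(S^1)^r$. Take the base point in $R$, with all $x_i>0$. Let $\xi_i$ rotate $x_i$ around $\infty$.

Apply Lemma 2.2 to the groups $\Gamma_{\{1,\dots,i\}}$ and $I_i=\langle\xi_i\rangle$. It gives $\mathcal D\subset\tilde\Gamma_S$ surjecting onto $G$, with kernel $\pi(R)$. Choose $\nu\in\mathcal D$ over $\sigma$.

Choose $P_i\in E$ near $0$ with $x(qP_i)=x_i$. Identify $E[q]$ with $\Omega_i$ by $u\mapsto x(P_i+u)$. Then $\xi_i$ acts by $-1$.

The element $\nu$ normalizes $\ker(\pi(R)\to\pi(B))$, so its image $\nu_i\in\tilde\Gamma_{\{i\}}$ normalizes $\langle\xi_i\rangle$. It therefore preserves both factors of $E[q]\rtimes\{\pm1\}$, and it acts on $\Omega_i$ by some $\alpha_i\in\mathrm{Aut}(E[q])$.

Identify the groups $\tilde\Gamma_{\{i\}}$ by moving base points along the real axis. The $\nu_i$ have the same image in $\tilde\Gamma_\emptyset$, so by Lemma 2.1 they differ by powers of the meridian at $\infty$. Thus $\alpha_i=\pm\alpha$ for a single $\alpha$.

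Now take $\omega=t$. The component of $p^{-1}(R)$ through $\omega$ lies in a tubular neighbourhood of $B_t$, and it fibres over $B_t$ with connected fibres. So $j_\omega(\pi(R)\cap\Gamma_\omega)=H(t)$. In the same way, $\nu\omega=(\pm\alpha t_i)$ gives $H(\alpha t)$. Since $\nu$ normalizes $\pi(R)$, Lemma 3.1 finishes the proof. ∎

## 4. Elliptic arrangements

Let $\mathcal E^n$ be the fibre power over $B$. For $m\in\mathbb Z^n$, put $m(P)=\sum m_iP_i$. Let $Z_n$ be the complement in $\mathcal E^n$ of all divisors $m(P)=0$ with $m\neq0$. For $n\geq1$, set
$$H_n=\pi(Z_n/\{\pm1\}),\qquad K_n=\ker\Big(H_n\to\pi(\mathcal E^n/\{\pm1\})=\hat{\mathbb Z}^{2n}\rtimes(\pi(B)\times\{\pm1\})\Big).$$
Set $H_0=\pi(B)$ and $K_0=1$. At each level, $K_n$ is generated by the loops in a fibre that lift to loops in the universal cover $\mathbb C^n$ of $E^n$.

Let $\Pi_n$ and $\tilde\Pi_n$ be the limits of $\Gamma_S$ and $\tilde\Gamma_S$ over finite sets $S\subset(\mathbb Z^n\smallsetminus0)/\{\pm1\}$. The functions $x(m(P))$ define a map $H_n\to\Pi_n$.

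An injection $\mathbb Z^{n'}\to\mathbb Z^n$ induces compatible maps $H_n\to H_{n'}$ and $\tilde\Pi_n\to\tilde\Pi_{n'}$. It sends $K_n$ **onto** $K_{n'}$, because $\mathbb C^n\to\mathbb C^{n'}$ is a linear surjection.

We describe $\Phi_n=\ker(H_n\to H_{n-1})$. For a finite set $A\subset(\mathbb Z^{n-1}\smallsetminus0)/\{\pm1\}$ and an integer $d\geq1$, put
$$\rho_{A,d}:\Pi_n\to\Gamma_{A\cup\{de_n\}},\qquad \Psi_A=\ker(\Gamma_{A\cup\{de_n\}}\to\Gamma_A).$$
The cover $P_n\mapsto x(dP_n)$ defines an open subgroup $\Phi_{A,d}\subset\Psi_A$. The source of this cover is a punctured copy of $E$, or of $E/\{\pm1\}$ if $n=1$. These punctured curves are cofinal among the levels of the fibre. Hence
$$\Phi_n=\varprojlim\Phi_{A,d},$$
where the transition maps fill punctures and the projections are the $\rho_{A,d}$. By induction on $n$, the $\rho_{A,d}$ are jointly injective on $H_n$. We regard $H_n$ as a subgroup of $\Pi_n$.

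Trivialize the Lie algebra of $\mathcal E$ by $dx/2y$. Use the tangential base point $P_i=\exp z_i$ with $0<z_n\ll\dots\ll z_1\ll1$, and let $\mu_i\in K_n$ rotate $z_i$. Then $\mu_n\in\Phi_n$ and $\rho_{A,d}(\mu_n)=\xi^2$, where $\xi\in\Psi_A$ is the meridian of $\infty$.

The next lemma is an irreducibility statement at torsion points, in the spirit of [Z]. A *torsion curve* is the analytic continuation over $B$ of a torsion point of $E^n$.

**Lemma 4.1.** *Let $Z$ be a level of $Z_n$, let $Q$ be a finite quotient of $\pi(Z)$, and let $D\geq1$. There is a torsion curve in $Z$, of order prime to $2D$, whose fundamental group has image in $Q$ containing the image of $K_n$.*

*Proof.* Let $\Sigma\subset\mathbb Z^n$ be the finite set defining $Z$. We may assume that it contains the basis vectors. Write points of $E^n$ as
$$(u,v)\in(\mathbb R/\mathbb Z)^n\times(\mathbb R/\mathbb Z)^n,$$
and let $T\subset E^n$ be the fibre of $Z$.

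Then $Z=(\tilde B\times T)/\pi_1(B)$, where $\pi_1(B)$ acts on $T$ through a subgroup of finite index in $SL_2(\mathbb Z)$. The $Q$-cover of $Z$ comes from a $\pi_1(B)$-equivariant $Q$-cover $T'\to T$. Let $t$ be a torsion point with lift $t'$. The image in $Q$ of the group of its torsion curve consists of those $g$ for which $gt'$ and $t'$ lie in one $\pi_1(B)$-orbit.

Let $O\subset T$ be defined by $m(v)\neq0$ for all $m\in\Sigma$, and let $O'\subset T'$ be its preimage. Translation in $u$ lifts to an action of $\mathbb R^n$ on $O'$, in which $|Q|\mathbb Z^n$ acts trivially.

Choose $h\in\pi_1(B)$ acting by $(u,v)\mapsto(u+kv,v)$, with $k\geq1$. On $O$ we may represent $v$ in $(0,1)^n$. On $O'$, the map $h$ and translation by $kv$ commute, and they differ by an automorphism of the finite cover $O'\to O$. This automorphism has finite order, since $O$ has finitely many components.

So there is a positive multiple $r$ of $|Q|$ such that **a power of $h$ acts on $O'$ as translation by $rv$**. Choose $r$ so that the same holds with $u$ and $v$ exchanged.

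Take distinct primes $p_1,\dots,p_n$, larger than $2rD$ and than the absolute values of all entries in $\Sigma$. Call $(u,v)\in\mathbb R^{2n}$ a *grid point* if
$$u_i,v_i\in\tfrac r{p_i}\mathbb Z\smallsetminus\mathbb Z\quad\text{for all }i.$$
At a grid point, $m(u)$ and $m(v)$ are non-integral for all $m\in\Sigma$.

If $(u,v)$ and $(u',v)$ are grid points, the Chinese remainder theorem gives an integer $a$ with
$$arv\equiv u'-u\pmod{r\mathbb Z^n}.$$
Hence any lift to $T'$ of the segment joining them has both ends in one $\pi_1(B)$-orbit. The same holds for segments with $u$ constant.

The image of $K_n$ in $Q$ is normal. It is generated by finitely many loops in the preimage of $T$ in $\mathbb R^{2n}$. If the $p_i$ are large, these loops can be uniformly approximated by closed chains of such segments, based at a common grid point $t$. This point has order $p_1\cdots p_n$ and satisfies the lemma. ∎

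Let $N_n$ be the normalizer of $K_n$ in $\tilde\Pi_n$. The maps $\tilde\Pi_n\to\tilde\Pi_{n'}$ above send $N_n$ into $N_{n'}$.

**Proposition 4.2.** *For $n\geq1$:*

1. *$N_n$ surjects onto $G$.*
2. *$N_n$ preserves the $\Phi_n$-conjugacy class of $\langle\mu_n\rangle$.*
3. *$N_n\cap\Pi_n=H_n$.*

*Proof.* (1) Let $\nu\in\tilde\Pi_n$ lie over $\sigma$. Let $H^{(D)}\subset H_n$ be the preimage of $D\hat{\mathbb Z}^{2n}\rtimes(\pi(B)\times\{\pm1\})$.

Fix $D$, a finite set $S$ containing all $e_i$ and all $e_i\pm e_j$ with $i\neq j$, and a finite characteristic quotient $Q$ of $\Gamma_S$. Choose a level $Z$ that maps to $M_S$. By the choice of $S$, the map $Z/\{\pm1\}\to M_S$ is injective.

By Lemmas 4.1 and 3.2, the image of $\nu K_n\nu^{-1}$ in $Q$ is conjugate into the image of the group of a torsion curve in $Z/\{\pm1\}$, of order prime to $D$. Here we use $m(\alpha t)=\alpha\,m(t)$. Such a curve lifts along multiplication by $D$, so its group is conjugate into $H^{(D)}$ at this level.

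Let $S$, $Q$ and $D$ vary. By compactness, we can multiply $\nu$ by an element of $\Pi_n$ so that
$$\nu K_n\nu^{-1}\subset\bigcap_DH^{(D)}.$$

Consider the map $\Pi_n\to\pi(B)\times\{\pm1\}$ whose second component is given by the square root of $x_{e_1}(x_{e_1}-1)(x_{e_1}-\lambda)$. Its kernel is normal in $\tilde\Pi_n$, and it meets $\bigcap_DH^{(D)}$ in $K_n$. So $\nu K_n\nu^{-1}\subset K_n$. In a profinite group this forces equality.

(2) Let $\nu\in N_n$ and $\mu'=\nu\mu_n\nu^{-1}$. This element lies in $K_n$ and is trivial in $\Pi_{n-1}$, so it lies in $\Phi_n$.

By (F1), $\rho_{A,d}\langle\mu'\rangle$ is a $\Psi_A$-conjugate of $\langle\xi^2\rangle$. It is therefore the meridian group, in the punctured curve $E$, of a point $u\in E[d]$. Its image in $\Phi_{\emptyset,1}$ is a meridian group of $0$, so $u=0$. Thus $\langle\mu'\rangle$ and $\langle\mu_n\rangle$ are conjugate in every $\Phi_{A,d}$, and hence in $\Phi_n$.

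(3) We first prove:

$(*)$ *If $h\in N_n\cap\Pi_n$ and $\rho_{A,d}(h)=1$ for all $A,d$, then $h=1$.*

By joint injectivity, $h$ centralizes $K_n$. We show by induction on $|S|$ that its image $h_S\in\Gamma_S$ is trivial. The case $S=\emptyset$ is given.

Let $m\in S$ have maximal Euclidean length, and write $m=dm_0$ with $m_0$ primitive. By induction, $h_S$ lies in the fibre group $\ker(\Gamma_S\to\Gamma_{S\smallsetminus\{m\}})$.

Take $u\in E$ of exact order $2d$. At a generic point of the divisor $m_0(P)=u$, we have $m'(P)=0$ exactly when $m'\in2\mathbb Zm$. A collision of marked points requires $0\neq m'\pm m''\in2\mathbb Zm$ for some $m',m''\in S$. By the choice of $m$, this forces $m'=m''=m$ up to sign.

So a meridian of this divisor, which lies in $K_n$, maps to the square of a meridian of the puncture $x(du)$ in the fibre group. We can take $du$ to be any point of order $2$. By Lemma 2.1, $h_S$ then lies in meridian groups of two different punctures. Abelianizing the fibre group gives $h_S=1$. This proves $(*)$.

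Now let $g\in N_n\cap\Pi_n$. By induction on $n$ and by (2), we may multiply $g$ by an element of $H_n$ so that it is trivial in $\Pi_{n-1}$ and normalizes $\langle\mu_n\rangle$. Lemma 2.1 gives
$$\rho_{A,d}(g)=\xi^{a(A,d)},\qquad a(A,d)\in\hat{\mathbb Z}.$$

The element $g^2\mu_n^{-a(A,d)}$ acts trivially on $\rho_{A,d}(K_n\cap\Phi_n)$. It therefore acts trivially on the quotient $\rho_{\emptyset,1}(K_n\cap\Phi_n)$, which contains the square of a meridian of $x=0$. Lemma 2.1 now gives $a(A,d)=a(\emptyset,1)$. Call this common value $a$. By $(*)$, $g^2=\mu_n^a$.

If $n=1$, the half-turn $\mu_1^{1/2}\in H_1$ maps to $\xi$, and $(*)$ gives $g=(\mu_1^{1/2})^a$.

If $n\geq2$, the unit $x_{e_1+e_n}-x_{e_1-e_n}$ defines a homomorphism $\Pi_n\to\hat{\mathbb Z}$. It sends $\mu_n$ to $1$, because $x(P_1+P_n)-x(P_1-P_n)$ has a simple zero along $P_n=0$. So $a$ is even, and $(*)$ gives $g=\mu_n^{a/2}$. In both cases $g\in H_n$. ∎

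## 5. Rational hyperplanes

Let $V\neq0$ be a finite-dimensional $\mathbb Q$-vector space. Let $X_V$ be the space of lines in $\mathrm{Hom}_{\mathbb Q}(V,\mathbb C)$, with all hyperplanes $\varphi(v)=0$ removed ($v\in V\smallsetminus0$). Put $\Lambda_V=\pi(X_V)$.

If $V=V'\oplus\mathbb Qv$ with $V'\neq0$, then $X_V\to X_{V'}$ is a limit of fibrations, with fibre $\mathbb C\smallsetminus\varphi(V')$. So $\Lambda_V$ is an iterated extension of surjective limits of non-abelian free profinite groups. In particular it has trivial centre.

**Theorem 5.1.** *There are extensions of profinite groups $1\to\Lambda_V\to\tilde\Lambda_V\to G\to1$ with the following properties.*

1. *The outer action of $G$ extends the Galois action.*
2. *For each linear injection $V'\to V$, the surjection $\Lambda_V\to\Lambda_{V'}$ extends to a map $\tilde\Lambda_V\to\tilde\Lambda_{V'}$ over $G$. In particular, the outer actions of $G$ and $GL(V)$ commute.*
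3. *Each $\sigma\in G$ sends every meridian to a conjugate of its $\chi(\sigma)$-th power.*

*Proof.* Take $V=\mathbb Q^n$. Let $L_n\cong\mathbb C^\times\times X_V$ be the complement of the rational linear hyperplanes in $\mathbb C^n$. Let $c=\mu_1\cdots\mu_n$ be the scalar rotation, and let $c^{1/2}\in H_n$ be the half-turn. Let $C_n$ be the centralizer of $c$ in $H_n$.

We claim that the exponential map near the zero section gives an isomorphism
$$\pi(B)\times\pi(L_n/\{\pm1\})\xrightarrow{\ \sim\ }C_n. \tag{5.1}$$

On $\Psi_A$, the element $c$ acts as a nonzero power of a Dehn twist. The twist is about the boundary of a small disc around $\infty$ that contains the base point and all $x(m(P))$ with $m\in A$. By Lemma 2.1, the centralizer of $c$ in $\Phi_{A,d}$ is the group of the component around $0$ of the preimage of this disc.

That component is homotopy equivalent to
$$\{z_n: dz_n\neq0,\ dz_n\neq\pm m(z)\text{ for }m\in A\},$$
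taken modulo $\pm1$ if $n=1$. These spaces are cofinal among the levels of the fibre on the left side of (5.1). So (5.1) is an isomorphism on the kernels of the projections from $n$ to $n-1$. The claim follows by induction, starting from $C_0=\pi(B)$.

Let $\tilde C_n$ be the normalizer of $\langle c\rangle$ in $N_n$. The group
$$I=\langle c^{1/2},\mu_2,\dots,\mu_n\rangle$$
injects into $\Pi_n^{\rm ab}$, as the units $x_{e_i}$ show. Hence $\tilde C_n\cap H_n=C_n$.

By Proposition 4.2, Lemma 2.2 applies to $H_n\to\dots\to H_0$ inside $N_n$, with $I_1=\langle\mu_1^{1/2}\rangle$ and $I_i=\langle\mu_i\rangle$ for $i>1$. It gives a subgroup $\mathcal D\subset N_n$ that surjects onto $G$ and normalizes $I$. Since $I$ injects into $\Pi_n^{\rm ab}$, the group $\mathcal D$ acts on $I$ by $\chi$. Thus $\mathcal D\subset\tilde C_n$, and $\tilde C_n$ is an extension of $G$ by $C_n$.

By (5.1), $(C_n\cap K_n)/\langle c\rangle=\Lambda_V$. The kernel of the action of $C_n$ on this group is $\pi(B)\times\langle c^{1/2}\rangle$, which is therefore normal in $\tilde C_n$. Define
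$$\tilde\Lambda_V=\tilde C_n\big/\big(\pi(B)\times\langle c^{1/2}\rangle\big).$$

For (1), the arithmetic fundamental group of $Z_n/\{\pm1\}$ maps into $N_n$. Blowing up the zero section gives the exceptional divisor $B\times\mathbb P^{n-1}$ over $\mathbb Q$. Its decomposition group normalizes $\langle c\rangle$ and induces the usual outer Galois action on $\Lambda_V$.

For (2), rescale the injection so that it maps $\mathbb Z^{n'}$ into $\mathbb Z^n$, and connect base points near the zero section. Then $N_n\to N_{n'}$ sends $c$ to $c$ and induces the required map.

For (3), the group $\mathcal D$ gives the assertion for $\mu_n$. The other hyperplanes follow from (2). ∎

**Remark.** This action lifts the usual one on $\pi(\mathbb P^1\smallsetminus\{0,1,\infty\})$. Indeed, forget all marked points except $0$, $x(P_1)$ and $x(P_1\pm P_2)$. This gives a $G$-equivariant map to $\pi(M_{0,4})$. At the zero section, the cross-ratio of these four points tends to
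$$\frac{(z_1+z_2)^2-(z_1-z_2)^2}{(z_1+z_2)^2-z_1^2}=\frac{4z_1}{2z_1+z_2},$$
which is a coordinate on $\mathbb P^1$.

## 6. Radical extensions and the proof of Theorem A

Let $\mathcal T_V$ be the group of triples $(\nu,\sigma,g)\in\mathrm{Aut}(\Lambda_V)\times G\times GL(V)$ in which $\nu$ represents the outer action of $\sigma g$. By Theorem 5.1(2), it is an extension of $G\times GL(V)$ by $\Lambda_V$. The triples with $g=1$ form $\tilde\Lambda_V$. The triples with $\sigma=1$ are the lifts of $GL(V)$ to the pro-universal cover of $X_V$.

Suppose now that $V$ is a vector space over a number field $F$. For an embedding $\iota:F\to\mathbb C$, let $X_V^\iota\subset X_V$ be the locus of $\iota$-linear forms. It is a projective space with all $F$-rational hyperplanes removed. Put $\Lambda^\iota=\pi(X_V^\iota)$.

Let $V=V'\oplus Fv$ with $V'\neq0$, and put $V''=V'\oplus\mathbb Qv$. Then:

$(\dagger)$ *The fibre of $X_V^\iota\to X_{V'}^\iota$ maps isomorphically onto the fibre of $X_{V''}\to X_{V'}$.*

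Indeed, both fibres are $\mathbb C\smallsetminus\varphi(V')$. By induction on $\dim_FV$, the group $\Lambda^\iota$ injects into $\Lambda_V$ and has trivial centre.

The group $F^\times\subset GL(V)$ fixes $X^\iota_V$ pointwise. A base point there gives a lift
$$s_\iota:F^\times\to\mathcal T_V$$
that commutes with $\Lambda^\iota$. The pair $(s_\iota,\Lambda^\iota)$ is defined up to $\Lambda_V$-conjugacy.

Call $F$ *radical* if it is obtained from $\mathbb Q$ by successively adjoining elements $\theta$ such that $\theta^\ell$ lies in the previous field for some prime $\ell$. For such fields we recognize the $s_\iota$ by Smith theory. Related uses of torsion in profinite groups appear in [LS1] and [BZ].

**Proposition 6.1.** *Let $F$ be radical.*

1. *The centralizer of $s_\iota(F^\times)$ in $\Lambda_V$ is $\Lambda^\iota$.*
2. *The $s_\iota$ are pairwise non-conjugate under $\Lambda_V$.*
3. *$\tilde\Lambda_V$ permutes their conjugacy classes.*

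*Proof.* The case $F=\mathbb Q$ is trivial. Let $F=F_0(\theta)$, where $\theta\notin F_0$ and $\theta^\ell\in F_0$, and assume the result for $F_0$.

Fix $\kappa:F_0\to\mathbb C$. Then $\theta$ acts on $X_V^\kappa$ with order $\ell$. Its fixed locus is the union of its projectivized eigenspaces. These are the $X_V^\iota$ with $\iota$ extending $\kappa$. Connect their base points inside $X_V^\kappa$, so that each such $s_\iota$ restricts to $s_\kappa$.

**Claim.** *Let $J\in\mathcal T_V$ lie over $(1,\theta)$. Suppose that $J$ commutes with $s_\kappa(F_0^\times)$ and that $J^\ell=s_\kappa(\theta^\ell)$. Then there is exactly one pair $(\iota,h\Lambda^\iota)$, with $\iota$ extending $\kappa$ and $h\in\Lambda^\kappa$, such that $J=hs_\iota(\theta)h^{-1}$.*

By (1) for $F_0$, we have $J\in\Lambda^\kappa s_\iota(\theta)$. So $J$ is a lift of $\theta$ to the pro-universal cover of $X^\kappa_V$. It generates a group $C$ of order $\ell$ there.

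Let $Y$ run over the connected finite Galois covers of $\theta$-stable levels of $X_V^\kappa$ to which $J$ descends. They are cofinal among the connected finite covers of all levels.

The levels that are iterated fibrations by punctured lines are also cofinal. They are aspherical. Their fundamental groups are iterated extensions of finitely generated free groups, and so are good in Serre's sense [S, I.2.6]. Therefore
$$\varinjlim_YH^i(Y;\mathbb F_\ell)=0\qquad(i>0).$$
The Borel spectral sequence gives $\varinjlim H^i_C(Y;\mathbb F_\ell)=H^i(C;\mathbb F_\ell)=\mathbb F_\ell$ for every $i\geq0$.

All the $Y$ are manifolds of the same dimension. For $i$ above that dimension, the localization theorem [Br, VII.1] gives natural isomorphisms
$$H_C^i(Y;\mathbb F_\ell)\cong H_C^i(Y^C;\mathbb F_\ell)\cong\bigoplus_jH^j(Y^C;\mathbb F_\ell).$$
So $\varinjlim H^*(Y^C;\mathbb F_\ell)$ has total dimension one. It follows that no $Y^C$ is empty and that $\varprojlim\pi_0(Y^C)$ is a single point.

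Now $Y^C$ is a union of components of the preimage of $\bigsqcup_\iota X_V^\iota$. In the limit, the components over $X_V^\iota$ are indexed by the cosets $h\Lambda^\iota$. The element $J$ fixes such a component pointwise exactly when $J=hs_\iota(\theta)h^{-1}$. This proves the Claim.

Put $R=F_0^\times\theta^{\mathbb Z}$. The Claim for $J=s_\iota(\theta)$ shows that the centralizer of $s_\iota(R)$ in $\Lambda_V$ is $\Lambda^\iota$. This gives (1).

Suppose that $s_\iota$ and $s_{\iota'}$ are conjugate. By induction, $\iota$ and $\iota'$ extend the same $\kappa$, and the conjugating element lies in $\Lambda^\kappa$. The Claim gives $\iota=\iota'$, proving (2).

For (3), let $s=\nu s_{\iota_0}\nu^{-1}$ with $\nu\in\tilde\Lambda_V$. By induction and the Claim, we may change $\nu$ by an element of $\Lambda_V$ so that $s$ agrees with some $s_\iota$ on $R$. Comparing centralizers gives $\nu\Lambda^{\iota_0}\nu^{-1}=\Lambda^\iota$.

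For $a\in F^\times$, the element $s(a)s_\iota(a)^{-1}\in\Lambda_V$ then centralizes both $s_\iota(R)$ and $\Lambda^\iota$. So it lies in the centre of $\Lambda^\iota$, which is trivial. Hence $s=s_\iota$. ∎

**Proof of Theorem A.** For radical $F$, Proposition 6.1 defines an action of $G$ on the finite set $\mathrm{Hom}(F,\mathbb C)$. It has the following properties.

- It is continuous, because each stabilizer is the image of a closed subgroup of $\tilde\Lambda_V$, namely the centralizer of $s_\iota$.
- It is independent of $V$, by Theorem 5.1(2) applied to an $F$-linear injection $F\to V$.
- It is compatible with restriction to radical subfields, because the $s_\iota$ are.
- An element $\sigma\in G_{\mathbb Q}$ acts by $\iota\mapsto\sigma\iota$, by Theorem 5.1(1) and transport of structure.

Suppose that $F\subset\mathbb C$ is also Galois, and take $V=F$. An automorphism $\alpha$ of $F$ lies in $GL(V)$ and sends $X_V^\iota$ to $X_V^{\iota\alpha^{-1}}$. A lift of $\alpha$ therefore conjugates $s_\iota\circ\alpha^{-1}$ into the class of $s_{\iota\alpha^{-1}}$.

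Since $G$ and $GL(V)$ commute, the action of $G$ commutes with every map $\iota\mapsto\iota\alpha^{-1}$. It therefore has the form $\iota\mapsto\tau_F(\sigma)\iota$ for a continuous homomorphism $\tau_F:G\to\mathrm{Gal}(F/\mathbb Q)$.

The Galois radical fields form a directed family with union $\mathbb Q^{\rm sol}$. Put $\tau=\varprojlim\tau_F$. ∎

## 7. Proof of Theorem B

Choose a Galois radical field $F\subset\mathbb C$ over which the hyperplanes and the elements of $W$ are defined. Let $\iota$ be the inclusion. Let $z_1,\dots,z_n$ be the coordinates centred at $p$, and put
$$V_i=F\oplus Fz_1\oplus\dots\oplus Fz_i,\qquad V=V_n.$$
Then $X_V^\iota$ is $\mathbb C^n$ with all affine $F$-hyperplanes removed. We have $W\subset GL_F(V)$, and $\mathrm{Gal}(F/\mathbb Q)$ acts on $V$ through the coefficients.

**An extension acting on $\Lambda^\iota$.** Let $\mathcal N\subset\mathcal T_V$ consist of the elements $\nu$ that lie over a pair $(\sigma,g\,\tau_F(\sigma))$ with $g\in GL_F(V)$, and that satisfy
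$$\nu s_\iota(a)\nu^{-1}=s_\iota(\tau_F(\sigma)a)\qquad(a\in F^\times).$$

Every such pair has a lift in $\mathcal N$. Indeed, $\sigma$ moves embeddings by left multiplication by $\tau_F(\sigma)$, while $g\,\tau_F(\sigma)$ moves them by right multiplication by its inverse. Together they fix $\iota$. By Proposition 6.1(1) we obtain an exact sequence
$$1\to\Lambda^\iota\to\mathcal N\to GL_F(V)\rtimes G\to1.$$

For $\sigma\in G_{\mathbb Q}$, the pair $(\sigma,\tau_F(\sigma))$ acts on forms by $\varphi\mapsto\sigma\varphi\sigma^{-1}$. This is the usual Galois action on the coordinates $z_i$. So over $GL_F(V)\rtimes G_{\mathbb Q}$ we recover the usual geometric and Galois extension.

**Meridians.** We claim that $(g,\sigma)$ sends a meridian of $v=0$ to the $\chi(\sigma)$-th power of a meridian of $g\,\tau_F(\sigma)v=0$. This is clear for $\sigma=1$. It therefore suffices to treat $g=1$ and $v=z_n$.

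The subspaces $V'=V_{n-1}$ and $V''=V'\oplus\mathbb Qz_n$ are Galois-stable. So $\nu$ descends to $\Lambda_{V''}$ and to $\Lambda_{V'}$. By Theorem 5.1(3), it sends the meridian of $z_n=0$ to a conjugate of its $\chi(\sigma)$-th power in $\Lambda_{V''}$.

The conjugating element can be taken in $\ker(\Lambda_{V''}\to\Lambda_{V'})$, since monodromy fixes each puncture. By $(\dagger)$, this kernel is $\nu$-equivariantly isomorphic to $\ker(\Lambda^\iota\to\Lambda_{V'})$. This proves the claim.

**Descent to $U$.** Let $\mathcal N_W\subset\mathcal N$ be the preimage of $W\rtimes G$. It is a profinite group. The kernel of $\Lambda^\iota\to\pi(U)$ is generated by the meridians of the hyperplanes that meet $U$. This set of hyperplanes is stable under $W$ and under $\mathrm{Gal}(F/\mathbb Q)$, so the kernel is normal in $\mathcal N_W$. Dividing by it gives
$$1\to\pi(U/W)\to\overline{\mathcal N}\to G\to1. \tag{7.1}$$
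The pullback of (7.1) to $G_{\mathbb Q}$ is the arithmetic fundamental group of $U/W$.

**The section at $p$.** Use the tangential base point $0<z_n\ll\dots\ll z_1\ll1$, and let $\mu_i$ rotate $z_i$. Apply Lemma 2.2 to the groups $\pi(X_{V_i}^\iota)$ with $I_i=\langle\mu_i\rangle$, inside the preimage of $G$ in $\mathcal N$. Its hypotheses hold by Lemma 2.1 and by the statement on meridians, applied to each $V_i$.

We obtain a closed subgroup $\mathcal D$ that is an extension of $G$ by $\langle\mu_1,\dots,\mu_n\rangle$. It contains the tangential Galois section at $p$.

Since $p\in U$, all the $\mu_i$ are trivial in $\pi(U)$. So the image of $\mathcal D$ in $\overline{\mathcal N}$ is a continuous section of (7.1), and it extends the Galois section defined by $p$. Conjugation by this section is the required action. ∎
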